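\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newcommand{\QED}{{\hfill$\Box$\medskip}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\begin{center}
{\Large \bf A gap theorem for Einstein manifolds\\ which dominate a hyperbolic manifold}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{.5cm}
\begin{abstract}
Let $M$ be a closed hyperbolic four-manifold of large injectivity radius $R$. We prove that an Einstein manifold $N$ with a map of degree $d\neq0$ onto $M$ is either a Riemannian covering of $M$, up to scale, or satisfies $\chi(N)>|d|\chi(M)+e^{cR}$, where $c>0$ is universal. The exponential order is optimal. This is a new obstruction to Einstein metrics: it shows that $M\#\,l(S^2\times S^2)$ has none when $l\geq1$ is below an exponential function of $R$. It follows from a gap theorem for the volume which holds in every dimension $n\geq4$.
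\end{abstract}

\section{Introduction}

Let $N$ be a closed oriented smooth four-manifold. If $g$ is an Einstein metric on $N$, its curvature is tied to the Euler characteristic and the signature by
\begin{equation}\label{GB}
2\chi(N)\pm3\tau(N)=\frac1{4\pi^2}\int_N\Big(2|W_\pm|^2+\frac{s_g^2}{24}\Big)\,dvol_g .
\end{equation}
The standard obstructions to the existence of $g$ come from lower bounds for the right hand side; see \cite{LeBrun2} for a recent survey. The trivial bound is the Hitchin--Thorpe inequality. LeBrun \cite{LeBrun} obtained better ones from Seiberg--Witten theory. Petean \cite{Petean} computed the Yamabe invariant after surgery, and deduced that adding copies of $S^1\times S^3$ to a complex hyperbolic surface destroys all Einstein metrics. If $N$ has a map of degree $d$ onto a closed real hyperbolic manifold $M$, the entropy theorem of Besson, Courtois and Gallot \cite{BCG} gives
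\begin{equation}\label{linear}
2\chi(N)-3|\tau(N)|\geq2|d|\,\chi(M);
\end{equation}
see Sambusetti \cite{Sambusetti} and Kotschick \cite{Kotschick}.

\vspace{.3cm}

In these results the new summands lower $2\chi-3|\tau|$ until a linear inequality fails. They give no information about $M\#(S^2\times S^2)$. This manifold satisfies (\ref{linear}) strictly, its Seiberg--Witten invariants vanish, and both of its summands are Einstein. We will show that the equality case of the theorem of Besson, Courtois and Gallot is followed by a wide gap, and that such manifolds lie in it.

All closed manifolds below are connected and oriented, and hyperbolic means of constant curvature $-1$. Our main result is the following.

\begin{theorem}\label{main}
Let $n\geq4$ and $0<\varepsilon<1$. There are constants $c,R_0>0$, depending only on $n$ and $\varepsilon$, with the following property. Let $M^n$ be a closed hyperbolic manifold of injectivity radius $R\geq R_0$, let $(N^n,g)$ be closed with $Ric_g=-(n-1)g$, and let $f:N\to M$ have degree $d\neq0$. If
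$$\Vol(N)\leq|d|\Vol(M)+e^{cR},$$
then the sectional curvatures of $g$ lie in $[-1-\varepsilon,-1+\varepsilon]$, and $f$ lifts to a homotopy equivalence between $N$ and a $|d|$-sheeted covering of $M$.
\end{theorem}

The inequality $\Vol(N)\geq|d|\Vol(M)$ and its equality case are proved in \cite{BCG}. The closest earlier result is due to Bessi\`eres, Besson, Courtois and Gallot \cite{BBCG}. Assuming only $Ric_g\geq-(n-1)g$, they show that a map of degree one is homotopic to a diffeomorphism when the excess of volume is less than a small constant, which depends on an upper bound for the diameter of $M$. In Theorem \ref{main} the diameter is unrestricted and the excess is allowed to be very large. In particular $N$ may a priori contain many regions where the geometry is collapsed or far from hyperbolic, and the problem is to show that there are none.

\vspace{.3cm}

The proof compares two estimates for the quantity $\text{area}-(n-1)\,\text{volume}$ of a large ball of $N$. The Bishop--Gromov inequality bounds it from above. The isoperimetric inequality of hyperbolic space, carried over to $N$ by the natural map of \cite{BCG}, bounds it from below. The two bounds are compatible only if the ball has almost the hyperbolic volume or a small fraction of it, and connectedness excludes the second case.

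The idea of playing a sharp Sobolev inequality against volume comparison is not new. It appears in work of Ledoux \cite{Ledoux}, and in the rigidity theorems of Dutta--Javaheri \cite{DJ} and Li--Qing--Shi \cite{LQS} for conformally compact manifolds. The quantity above is the brane action of Witten and Yau \cite{WY}. What is needed here is to make the comparison on a closed manifold, where a ball may meet uncontrolled regions and its image may wrap around $M$. The main tool for this is the isoperimetric inequality of Section 3.

\vspace{.3cm}

In dimension four the volume is controlled by the Euler characteristic, and we obtain a topological obstruction.

\begin{theorem}\label{four}
There are universal constants $c,R_0>0$ with the following property. Let $M$ be a closed hyperbolic four-manifold of injectivity radius $R\geq R_0$, and let $(N,g)$ be a closed Einstein four-manifold with a map $f:N\to M$ of degree $d\neq0$. Then either
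$$\chi(N)>|d|\,\chi(M)+e^{cR},$$
or a multiple of $g$ is hyperbolic and $f$ is homotopic to a Riemannian covering.
\end{theorem}

\begin{theorem}\label{sums}
With $M$, $R$ and $c$ as in Theorem \ref{four}, let $X$ be any closed four-manifold which is not a homotopy sphere and has $\chi(X)\leq e^{cR}$. Then $M\#X$ carries no Einstein metric.
\end{theorem}

The Einstein metrics of Fine and Premoselli \cite{FP} show that the exponential order in Theorem \ref{four} cannot be improved. This is explained in the last section, together with some examples. We do not compute $c$, we do not treat complex hyperbolic $M$, and for $n\geq5$ we do not prove that the metric in Theorem \ref{main} is exactly hyperbolic.

\section{The natural map}

We keep the notation of Theorem \ref{main}, orient $N$ so that $d>0$, and call $g_0$ the metric of $M$. The volume of a ball of radius $t$ in ${\bf H}^n$ is denoted by $v(t)$, and the open $\rho$-neighbourhood of a set $Z\subset N$ by $Z_\rho$. In this section we show that $f$ is almost a local isometry outside a set whose volume is comparable to the excess.

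\begin{proposition}\label{chart}
There are $r_1\in(0,1/4)$ and $c_1>0$, depending only on $n$, and for each small $\delta>0$ a constant $C=C(n,\delta)$, such that the following holds. Suppose that $R\geq1$ and $k\geq\Vol(N)-d\Vol(M)+1$. Then there are an open set $Z\subset N$ and a smooth local diffeomorphism $u$ from $G=(N-Z)_1$ to $M$, homotopic to $f|_G$, such that, with $h=u^*g_0-g$:
\begin{enumerate}
\item[(a)] $\Vol(Z_\rho)\leq Cke^{(n-1)\rho}$ for all $\rho>0$;
\item[(b)] $|h|+|\nabla h|\leq\delta$ on $G$, and $\Vol B(y,r)\geq c_1r^n$ for $y\in G$ and $r\leq r_1$;
\item[(c)] $\int_{N-Z}|h|^{7/5}\leq Ck$.
\end{enumerate}
\end{proposition}

It will matter that the exponent in (c) is less than $3/2$. The exponent $2$ would not be enough in dimensions four and five.

\vspace{.3cm}

We first recall the facts that we use from \cite{BCG}; see also \cite{BBCG}. For each $\kappa>n-1$ there is a $C^1$ map $F:N\to M$ homotopic to $f$. On universal covers, $F(y)$ is the barycenter of a probability measure $\nu_y$ on $\partial{\bf H}^n$, and $\nu_{y'}\leq e^{2\kappa\, d(y,y')}\nu_y$. Let $B_\theta$ be the Busemann functions, so that $\nabla dB_\theta=g_0-dB_\theta\otimes dB_\theta$, and put $H=\int dB_\theta\otimes dB_\theta\,d\nu_y(\theta)$ at $F(y)$. Then $H$ is positive definite of trace one, and
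\begin{equation}\label{dF}
(I-H)\,dF=\kappa\,H^{1/2}A\,(H')^{1/2},
\end{equation}
where $\|A\|\leq1$ and $H'$ is non-negative symmetric of trace one. Moreover,
$$\frac{(\det H)^{1/2}}{\det(I-H)}\leq\Big(\frac n{(n-1)^2}\Big)^{n/2},$$
and the left side is close to this bound only when $H$ is close to $I/n$ \cite[Appendix B]{BCG}.

It follows that $|\Jac F|\leq(\kappa/(n-1))^n$, so $\Vol(N)\geq d\Vol(M)$. The function
$$E=(\kappa/(n-1))^n-\Jac F$$
is non-negative. We take $\kappa\leq n$ so close to $n-1$ that $\int_NE\leq k$, and closer still when needed. At a point where $E$ is small, (\ref{dF}) shows that $H$ and $H'$ are close to $I/n$ and that $dF$ is close to an orientation preserving isometry.

Let $\lambda$ be the largest eigenvalue of $H$. By (\ref{dF}), $\|dF\|\leq\kappa/(1-\lambda)$, and by the definition of $H$, $|d\lambda|\leq2\kappa+2\|dF\|$. Put $r_0=1/(40n)$. If $\lambda(y)\leq1/2$, these two inequalities give $\lambda\leq3/4$ and $\|dF\|\leq4n$ on $B(y,r_0)$.

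\vspace{.3cm}

{\it Proof of Proposition \ref{chart}}. There are three steps.

\vspace{.2cm}

{\it Step 1: regularity where $E$ is small.} We claim that there is $r_1=r_1(n)$ with the following property. For each $\delta_1>0$ there is $\eta>0$ such that, if $\kappa\leq n-1+\eta$ and the average of $E$ on $B(y,r_0)$ is at most $\eta$, then the harmonic radius at $y$ is at least $4r_1$ and there is a map $I_y:B(y,2r_1)\to M$ with
$$\sup d(I_y,F)+\|I_y^*g_0-g\|_{C^6}\leq\delta_1 .$$

Consider a sequence of such balls with $\eta\to0$. By volume doubling, $E$ tends to zero at some point of $B(y,r_0/2)$. Hence $\|dF\|\leq4n$ on $B(y,r_0/2)$, and the mean square distance of $dF$ from the orientation preserving isometries tends to zero on this ball.

Let $r>0$ be small, and let $F^1,\dots,F^n$ be the components of $F$ in oriented normal coordinates at $F(y)$. The one-forms
$$\gamma^a=\pm*(dF^1\wedge\dots\wedge\widehat{dF^a}\wedge\dots\wedge dF^n)$$
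are weakly coclosed. With the appropriate signs, the average of $|dF^a-\gamma^a|^2$ on $B(y,4r)$ is $O(r^4)+o(1)$. Let $b^a$ be the harmonic function on this ball with the boundary values of $F^a$. Since
$$\int|d(b^a-F^a)|^2=\int\langle\gamma^a-dF^a,\,d(b^a-F^a)\rangle,$$
the average of $|\langle db^a,db^c\rangle-\delta^{ac}|$ is $O(r^2)+o(1)$.

Thus we have $n$ harmonic functions whose gradients are almost orthonormal on average. By the almost splitting theorem of Cheeger and Colding (\cite{CC}; see \cite[Lemma 1.21]{CN}), $B(y,r)$ is Gromov--Hausdorff close to a Euclidean ball after rescaling. By Colding's theorem \cite{Colding} its volume is almost Euclidean. If $r=r(n)$ is small enough, Anderson's theorem \cite{Anderson} bounds the harmonic radius from below near $y$. As the metrics are Einstein, a subsequence converges smoothly on a ball of definite radius.

The maps $F$ subconverge uniformly to a Lipschitz map $F_\infty$. Weak continuity of the Jacobian gives $\Jac F_\infty=1$, and lower semicontinuity gives $|dF_\infty|^2\leq n$, almost everywhere. So $dF_\infty$ is an orientation preserving isometry almost everywhere, and $F_\infty$ is a smooth local isometry by Reshetnyak's theorem \cite{KMS}. Transporting $F_\infty$ back to the sequence gives the maps $I_y$ and proves the claim.

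Let $Z^0$ be the open set of points $y$ at which the average of $E$ on $B(y,r_0)$ exceeds $\eta$. Take a maximal $2r_0$-separated subset of $Z^0$. The balls of radius $r_0$ around its points are disjoint and have total volume at most $k/\eta$. By the Bishop--Gromov inequality,
\begin{equation}\label{bad}
\Vol(Z^0_\rho)\leq Cke^{(n-1)\rho}.
\end{equation}
Outside $Z^0$ the geometry is uniformly bounded. We will take $Z=Z^0_5$, so that (a) and the volume bound in (b) hold.

\vspace{.2cm}

{\it Step 2: a harmonic gauge.} Two of the maps $I_y$ are $C^0$-close on their overlap and both are almost isometric, so they are $C^6$-close there. Gluing them by a partition of unity and the center of mass, we get a map $u_0$ on $N-Z^0$ with
$$\sup d(u_0,F)+\|u_0^*g_0-g\|_{C^5}\leq\delta_2,$$
where $\delta_2\to0$ as $\delta_1\to0$.

For a small vector field $\xi$, put $u=\exp_{u_0}(du_0\,\xi)$. Regarded as a vector field on $N-Z^0$, the tension field of $u$ is
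$$\tau_0-P\xi+Q(\xi),\qquad P=\nabla^*\nabla+(n-1).$$
Here $\tau_0=O(\delta_2)$ in $C^{1,1/2}$ and $Q(0)=0$. On the ball of radius $\rho$ of $C^{3,1/2}$, the map $Q$ has Lipschitz constant $O(\delta_2+\rho)$ into $C^{1,1/2}$.

The operator $P$ is defined and invertible on all of $N$, and $\sup|\xi|\leq\sup|P\xi|$ by the maximum principle, whatever the geometry of $Z^0$. Choose a cutoff $\chi_0$ with bounded derivatives which is $0$ on $Z^0_2$ and $1$ outside $Z^0_3$. By the interior Schauder estimates on $N-Z^0_1$, the map
$$\zeta\mapsto\chi_0\big(\tau_0+Q(P^{-1}\zeta)\big)$$
is a contraction of a ball of radius $O(\delta_2)$ in the space of $C^{1,1/2}$ fields vanishing on $Z^0_2$. Let $\zeta$ be its fixed point and $\xi=P^{-1}\zeta$. Then $u$ is harmonic, hence smooth, on the open set $G^0=N-\overline{Z^0_3}$, which contains $G$, and $\|h\|_{C^2}=O(\delta_2)$. Since $u$ is uniformly close to $F$, it is homotopic to $f$. For small $\delta_2$ this proves (b).

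\vspace{.2cm}

{\it Step 3: the integral estimate.} In this step we use the hyperbolic metric $\bar g=u^*g_0$ on $G^0$. The metrics $g$ and $\bar g$ have the same Einstein constant, and the identity from $g$ to $\bar g$ is harmonic. So $g$ solves the Einstein equation in DeTurck's gauge with background $\bar g$ (see \cite[Lemma 2.1]{Shi}), which gives
$$|Lh|\leq C_n\big(|h||\nabla^2h|+|\nabla h|^2+|h|^2\big).$$
Here $L=\nabla^*\nabla-2$ on trace-free tensors and $L=\nabla^*\nabla+2(n-1)$ on multiples of $\bar g$.

Give $L$ Dirichlet conditions on $G^0$, and let $p=7/5$. For compactly supported trace-free tensors we have Koiso's inequality \cite{Koiso}
$$\int|\nabla h|^2\geq n\int|h|^2 .$$
So on such tensors $e^{-tL}$ has norm at most $e^{-(n-2)t}$ on $L^2$. By Kato's inequality \cite{HSU} it has norm at most $e^{2t}$ on $L^1$. Since $1/p=3/7+(4/7)/2$, interpolation bounds its norm on $L^p$ by
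$$e^{(2-4n/7)t}\leq e^{-2t/7}.$$
On multiples of $\bar g$ the norm is at most $e^{-2(n-1)t}$. Integrating in $t$ gives $\|h_1\|_{L^p}\leq C_n\|Lh_1\|_{L^p}$ for every smooth compactly supported $h_1$. If $h_1$ vanishes on $Z^0_4$, summing the local elliptic estimates improves this to
$$\|h_1\|_{W^{2,p}}\leq C_n\|Lh_1\|_{L^p}.$$

Apply this to $h_1=\chi_1h$, where $\chi_1$ has bounded derivatives and is $0$ on $Z^0_4$ and $1$ outside $Z^0_5$. We have
$$|Lh_1|\leq C_n\delta_2\big(|h_1|+|\nabla h_1|+|\nabla^2h_1|\big)+C_n{\bf 1}_{Z^0_5}.$$
For small $\delta_2$ the first term is absorbed, and (c) follows from (\ref{bad}).
\QED

\section{An isoperimetric inequality}

Define $\varphi$ on $[0,\infty)$ by
$$\varphi(v(t))=v'(t)-(n-1)v(t).$$
The isoperimetric inequality in ${\bf H}^n$ \cite{BZ} says that a set of volume $V$ has perimeter at least $(n-1)V+\varphi(V)$. Since $\varphi'(v(t))=(n-1)(\coth t-1)$, the function $\varphi$ is increasing and concave, with $\varphi(0)=0$ and $\varphi'(\infty)=0$. For $n\geq4$, $\varphi(v(t))$ is asymptotic to a positive multiple of $e^{(n-3)t}$. Hence
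\begin{equation}\label{alpha}
\varphi(V)\sim\text{const}\cdot V^\alpha\quad\text{as }V\to\infty,\qquad\alpha=\frac{n-3}{n-1}.
\end{equation}
We need this second term of the inequality, with almost the sharp constant, for sets which do not lift to ${\bf H}^n$.

Let $u:(G,\bar g)\to M$ be a local isometry; $G$ need not be complete. For a Lipschitz function $a\geq0$ with compact support in $G$, put
$$D(a)=\int\big(|\nabla a|-(n-1)a\big),\qquad\Lambda(a)=\int_0^\infty\varphi\big(\Vol\{a>\ell\}\big)\,d\ell .$$

\begin{proposition}\label{iso}
Let $0<\beta\leq1/6$. There are $\sigma_0,C>0$, depending only on $n$ and $\beta$, with the following property. If $u(\operatorname{supp}a)$ is covered by $m$ balls of radius one and $\sigma=me^{-\beta R}\leq\sigma_0$, then
$$\Lambda(a)\leq(1+8\beta^2)D(a)+\int_{\{|\nabla a|<a/4\}}a+C\sigma\int a .$$
\end{proposition}

We will cut $a$ into pieces with a partition of unity, in the manner of the IMS localization formula. An error of size $\beta^2\int a$ would be far too large for our purposes. The point is that the partition also produces a vector field whose divergence bounds the error by $\beta^2D(a)$.

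\vspace{.3cm}

For the construction let $0<\beta\leq1/2$. Let $d_1,\dots,d_m$ be the distance functions from the centers of the given balls. Choose $\zeta:[0,\infty)\to[0,1]$, with bounded derivatives, equal to $1$ on $[0,R-2]$ and to $0$ on $[R-1,\infty)$. Define
$$w_j=\zeta(d_j)^2(\cosh d_j)^{-\beta},\qquad U=\sum_jw_j .$$
These functions are smooth on $M$, and $U>1/2$ on the given balls. On the set where $U\geq1/4$ put
$$p_j=\frac{w_j}U,\qquad X=-\frac1\beta\nabla\log U,\qquad\Theta=\sum_j\frac{|\nabla p_j|^2}{p_j}=\sum_j\frac{|\nabla w_j|^2}{w_jU}-\frac{|\nabla U|^2}{U^2}.$$

At a given point, the terms with $d_j>R-3$ change $X$, $\nabla X$ and $\Theta$ by $O(\sigma)$. We first compute without them. Put $e_j=\nabla\log\cosh d_j$. Then
$$|e_j|\leq1,\qquad\nabla e_j=g_0-e_j\otimes e_j,\qquad X=\sum p_je_j,\qquad\nabla p_j=-\beta p_j(e_j-X).$$
Let $K=\sum p_j(e_j-X)\otimes(e_j-X)$ and $q=1-|X|^2$. Then $K\geq0$, $\tr K\leq q\leq1$, and
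\begin{equation}\label{hess}
\nabla X=g_0-X\otimes X-(1+\beta)K,\qquad\Theta=\beta^2\tr K\leq\beta^2q .
\end{equation}

\vspace{.2cm}

{\it Proof of Proposition \ref{iso}}. Consider the vector field $Y=\frac12(3-|X|^2)X=(1+q/2)X$. By (\ref{hess}),
$$\Div X\geq n-1-\beta q,\qquad\langle\nabla q,X\rangle=-2\nabla X(X,X)\geq-2q .$$
Therefore
$$\Div Y\geq(1+q/2)(n-1-\beta q)-q\geq n-1+\frac{n-3-3\beta}2\,q\geq n-1+\frac q4 .$$
Now restore the omitted terms. If $\sigma_0$ is small we have $|X|\leq2$, hence $|Y|\leq1$, and also $\Theta\leq1$ and
$$\Theta\leq4\beta^2\big(\Div Y-(n-1)\big)+C\sigma .$$
Pull everything back to $G$. Integration by parts gives $\int a\Div Y\leq\int|\nabla a|$, so
\begin{equation}\label{cost}
\int a\,\Theta\leq4\beta^2D(a)+C\sigma\int a .
\end{equation}

Since $\sum p_j=1$ and $\sum\nabla p_j=0$, the Cauchy--Schwarz inequality gives
$$\sum_j|\nabla(p_ja)|\leq\Big(\sum_j\frac{|p_j\nabla a+a\nabla p_j|^2}{p_j}\Big)^{1/2}=\big(|\nabla a|^2+a^2\Theta\big)^{1/2}.$$
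The right side is at most $|\nabla a|+2a\Theta$ where $|\nabla a|\geq a/4$, and at most $|\nabla a|+a$ elsewhere. By (\ref{cost}), $\sum_jD(p_ja)$ is bounded by the right side of the inequality we are proving. It remains to show that $\Lambda(a)\leq\sum_jD(p_ja)$.

Write $\varphi(V)=\int\min(V,V')\,d\mu(V')$, where $\mu=-\varphi''$ is a positive measure. Then
$$\Lambda(a)=\int\Big(\sup_{\Vol(S)\leq V'}\int_Sa\Big)\,d\mu(V').$$
This shows that $\Lambda$ is subadditive. It also shows that $\Lambda$ does not decrease when a function is pushed forward by $u$, that is, summed over the fibers of $u$. The push-forward $a_j$ of $p_ja$ is Lipschitz and satisfies $D(a_j)\leq D(p_ja)$. It is supported in a ball of radius $R-1$, which is isometric to a ball of ${\bf H}^n$. So $\Lambda(a_j)\leq D(a_j)$ by the coarea formula and the isoperimetric inequality. Hence
$$\Lambda(a)\leq\sum_j\Lambda(p_ja)\leq\sum_j\Lambda(a_j)\leq\sum_jD(p_ja).$$
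\QED

The same function shows that a small subset of $M$ can be enclosed in a union of handlebodies.

\begin{proposition}\label{handle}
There are $\sigma_0,C>0$, depending only on $n$, such that if $me^{-R/2}\leq\sigma_0$, then any $m$ balls of radius one in $M$ lie in the interior of a compact smooth domain $B$ with the following properties: $\Vol(B)\leq Cm^{2n-1}$, the complement $M^\circ=M-\operatorname{int}B$ is connected, and $\pi_1(M^\circ)\to\pi_1(M)$ is an isomorphism.
\end{proposition}

{\it Proof}. Take $\beta=1/2$ and $B=\{U\geq U_0\}$, for a regular value $U_0\in(1/4,1/2)$. At each point of $B$ some $w_j$ is at least $1/(4m)$, so that $\cosh d_j\leq16m^2$. This gives the volume bound.

The Hessian of $-2\log U$ is $\nabla X$. The form $X\otimes X+\frac32K$ is non-negative and has trace at most $3/2$, so at most one of its eigenvalues exceeds $3/4$. By (\ref{hess}), $\nabla X$ has at least $n-1$ eigenvalues greater than or equal to $1/4-O(\sigma_0)>0$. A small perturbation of $-2\log U$ is thus a Morse function which builds $B$ from handles of index $0$ and $1$. Dually, $M$ is obtained from $M^\circ$ by attaching handles of index $n-1$ and $n$. As $n\geq4$, these change neither $\pi_0$ nor $\pi_1$.
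\QED

\section{Computations of the volume of balls}

We will now prove Theorem \ref{main}. We use three small constants. The first, $\varepsilon_1$, will be chosen in terms of $n$ and $\varepsilon$. Then $\beta$ and $\delta$ will be chosen in terms of $n$ and $\varepsilon_1$. Put
$$T=\frac{\beta R}{2n},\qquad c=\frac\beta{28n},\qquad k=e^{cR}+1\leq2e^{T/14},$$
and let $Z$, $G$, $u$, $h$ be given by Proposition \ref{chart}. Constants $C$ may depend on $n,\beta,\delta$, while $C_n$ and $c_n$ depend only on $n$. The symbol $o(1)$ refers to $R\to\infty$, uniformly in all the other data.

For $x\in N$ write
$$\theta_x(t)=\frac{\Vol B(x,t)}{v(t)}.$$
By the Bishop--Gromov inequality, $\theta_x$ is non-increasing and at most $1$.

\begin{proposition}\label{dich}
If $\beta$ and $\delta$ are small and $R$ is large, there is no $x\in N$ with $1/2\leq\theta_x(T)\leq1-\varepsilon_1$.
\end{proposition}

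{\it Proof}. Fix $x$, and write $\theta=\theta_x$ and $V(t)=\Vol B(x,t)$. Let
$$\psi(t)=\max\{e^{(T-t)/2}-1,\,0\},\qquad a=\min\{1,d(\cdot,Z)\}\cdot\psi(d(x,\cdot)).$$
On $(0,T)$ we have $|\psi'|=(\psi+1)/2$. The natural size of the terms below is
$$J=\int_0^T|\psi'(t)|\,\varphi(v(t))\,dt,\qquad c_ne^{(n-3)T}\leq J\leq C_ne^{(n-3)T}.$$
We apply Proposition \ref{iso} to $a$ on $(G,u^*g_0)$.

By (b), the support of $a$ is covered by $m\leq Ce^{(n-1)T}$ balls of radius $r_1$ centered in $N-Z$, and their images lie in balls of radius one. Also $\int a\leq Ce^{(n-1)T}$. As $\beta R=2nT$, both $\sigma$ and $\sigma\int a$ tend to zero. Outside $Z_2$ we have $|\nabla a|\geq a/4$ almost everywhere, and by (a)
\begin{equation}\label{small}
e^{T/2}\Vol(Z_2)\leq Ce^{4T/7}=o(1)J .
\end{equation}
So Proposition \ref{iso} gives
\begin{equation}\label{one}
\Lambda(a)\leq(1+8\beta^2)D(a)+o(1)J .
\end{equation}

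Next we bound $D(a)$ from above. We replace $a$ by $\psi(d(x,\cdot))$ and $u^*g_0$ by $g$. The error on $Z_2$ is controlled by (\ref{small}). By H\"older's inequality, (c) and $V'\leq v'$, the error outside $Z_2$ is at most
\begin{align*}
C\int_{B(x,T)-Z}|h|\,e^{(T-d(x,\cdot))/2}&\leq Ck^{5/7}\Big(\int_0^Te^{7(T-t)/4}\,v'(t)\,dt\Big)^{2/7}\\
&\leq Ce^{5T/98}\,e^{2(n-1)T/7}.
\end{align*}
This is $o(1)J$, because $n-3-2(n-1)/7\geq1/7$ for $n\geq4$. Therefore
$$D(a)=\int_0^T|\psi'|\,\big(V'-(n-1)V\big)\,dt+o(1)J .$$
Since $\theta$ is non-increasing, $V'\leq\theta v'$ almost everywhere. Thus $V'-(n-1)V\leq\theta\varphi(v)$, and
\begin{equation}\label{two}
D(a)\leq\int_0^T|\psi'|\,\theta\,\varphi(v)\,dt+o(1)J .
\end{equation}

Finally we bound $\Lambda(a)$ from below. For $0<t<T$, the set $\{a>\psi(t)\}$ contains $B(x,t)-Z_1$. Its volume for $u^*g_0$ is therefore at least $(1-C_n\delta)(V(t)-Ck)$. Concavity of $\varphi$ gives
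\begin{equation}\label{three}
\Lambda(a)\geq(1-C_n\delta)\int_0^T|\psi'|\,\varphi(\theta v)\,dt-Cke^{T/2},
\end{equation}
and the last term is $o(1)J$. Combining (\ref{one}), (\ref{two}) and (\ref{three}),
\begin{equation}\label{key}
\int_0^T|\psi'|\,\big(\varphi(\theta v)-\theta\varphi(v)\big)\,dt\leq\big(C_n\delta+8\beta^2+o(1)\big)J .
\end{equation}

The integrand is non-negative, again by concavity. Suppose that $1/2\leq\theta(T)\leq1-\varepsilon_1$. For $T-\varepsilon_1/(4n)\leq t\leq T$ and large $T$ we have
$$1/2\leq\theta(t)\leq\theta(T)\,\frac{v(T)}{v(t)}\leq1-\varepsilon_1/2 .$$
On this interval (\ref{alpha}) gives
$$\varphi(\theta v)-\theta\varphi(v)=\big(\theta^\alpha-\theta+o(1)\big)\varphi(v)\geq c_n\varepsilon_1e^{(n-3)T}.$$
As $|\psi'|\geq1/2$, the left side of (\ref{key}) is at least $c_n\varepsilon_1^2J$. This is a contradiction when $C_n\delta+8\beta^2$ is small compared with $\varepsilon_1^2$ and $R$ is large.
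\QED

We now find one point at which $\theta_x(T)$ is close to $1$. Let $S$ be the set of points outside $Z_1$ where $|h|>T^{-2}$. By (b), each point of $S$ is the center of a ball of volume at least $c_nT^{-2n}$, contained in $N-Z$, on which $|h|\geq T^{-2}/2$. By (c), $S$ is covered by at most $CkT^{2n+3}$ balls of radius one. So the $(T+1)$-neighbourhood of $S\cup Z_1$ has volume at most
$$CkT^{2n+3}e^{(n-1)T}<v(R)\leq\Vol(M)\leq\Vol(N),$$
for large $R$.

Choose $x_0$ outside this neighbourhood. Then $|h|\leq T^{-2}$ on $B(x_0,T)$. Lifting radial geodesics through $u$, we see that
\begin{equation}\label{onto}
u(B(x_0,T))\supset B(u(x_0),T-1/T).
\end{equation}
Hence $\Vol B(x_0,T)\geq(1-C_nT^{-2})\,v(T-1/T)$, that is, $\theta_{x_0}(T)=1-o(1)$.

The function $x\mapsto\theta_x(T)$ is continuous and $N$ is connected. By Proposition \ref{dich} and monotonicity,
$$\theta_x(t)>1-\varepsilon_1\qquad\text{for all }x\in N\text{ and }t\leq T .$$

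This gives the curvature estimate if $\varepsilon_1=\varepsilon_1(n,\varepsilon)$ is small. Indeed, take any pointed sequence of Einstein manifolds satisfying the last inequality for $t\leq1$, with $\varepsilon_1\to0$. By \cite{Anderson} the harmonic radius is bounded below, and a subsequence converges smoothly. In the limit all unit balls have the hyperbolic volume, so the limit is hyperbolic by the equality case of Bishop's theorem. In particular $N$ is aspherical and $\pi_1(N)$ is torsion-free.

\vspace{.3cm}

It remains to study $f$. By (a) and (b), the image under $u$ of the boundary of $N-Z_1$ is covered by $m\leq Ck$ balls of radius one. Let $B$ and $M^\circ$ be given by Proposition \ref{handle}, with $B$ empty if $m=0$. The set
$$N^\circ=u^{-1}(M^\circ)\cap(N-Z_1)$$
is compact and lies in the interior of $N-Z_1$. So $u:N^\circ\to M^\circ$ is a finite covering. It is not empty, by (\ref{onto}), since $\Vol(B)\leq Ce^{(2n-1)T/14}<v(T-1)$.

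Let $\Gamma\subset\pi_1(N)$ be the image of the fundamental group of a component of $N^\circ$. Since $u$ is homotopic to $f$ and $\pi_1(M^\circ)=\pi_1(M)$, the homomorphism $f_*$ maps $\Gamma$ isomorphically onto a subgroup of finite index of $\pi_1(M)$. In particular $H_n(\Gamma;{\bf Z})\neq0$. The covering of $N$ corresponding to $\Gamma$ is aspherical, so it must be compact, and $\Gamma$ has finite index in $\pi_1(N)$.

The kernel of $f_*$ meets $\Gamma$ trivially. It is therefore finite, and hence trivial. So $f$ lifts to a homotopy equivalence onto the finite covering of $M$ corresponding to $f_*\pi_1(N)$. The number of sheets is $|d|$, and Theorem \ref{main} is proved.
\QED

\section{Four-manifolds with no Einstein metric}

Let $N$, $M$ and $f$ be as in Theorem \ref{four}. The image of $f_*$ has finite index, so $\pi_1(N)$ has exponential growth. The Einstein constant is then negative, and we rescale so that $Ric_g=-3g$. Adding the two formulas (\ref{GB}) gives
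$$\Vol(N)=\frac{4\pi^2}3\chi(N)-\frac16\int_N|W|^2,\qquad\Vol(M)=\frac{4\pi^2}3\chi(M),$$
and so
\begin{equation}\label{excess}
0\leq\Vol(N)-|d|\Vol(M)=\frac{4\pi^2}3\big(\chi(N)-|d|\chi(M)\big)-\frac16\int_N|W|^2 .
\end{equation}

Take the constants of Theorem \ref{main} for $n=4$ and $\varepsilon=1/2$, halve $c$, and increase $R_0$. If $\chi(N)\leq|d|\chi(M)+e^{cR}$, then (\ref{excess}) shows that Theorem \ref{main} applies. So $N$ is homotopy equivalent to a $|d|$-sheeted covering of $M$, and $\chi(N)=|d|\chi(M)$. Now (\ref{excess}) forces $W=0$. Hence $g$ is hyperbolic, and by Mostow rigidity $f$ is homotopic to a Riemannian covering. This proves Theorem \ref{four}.

\vspace{.3cm}

For Theorem \ref{sums}, let $N=M\#X$ and let $f$ be the map of degree one which collapses the summand $X$. We have $\chi(N)=\chi(M)+\chi(X)-2$. If $N$ had an Einstein metric, $f$ would be a homotopy equivalence by Theorem \ref{four}. Then $X$ would be simply connected with $H_2(X)=0$, that is, a homotopy sphere.
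\QED

{\it Remark}: No computation of the Yamabe invariant $Y$ could give this result by the method of \cite{Petean}, which uses the inequality $2\chi-3|\tau|\geq Y^2/96\pi^2$ when $Y\leq0$. If $X$ has positive scalar curvature, then $Y(M\#X)\geq Y(M)\geq-12\Vol(M)^{1/2}$ by \cite{Kobayashi}. So that method yields at best (\ref{linear}), which holds strictly for $X=\#\,l(S^2\times S^2)$ and every $l\geq1$.

\vspace{.3cm}

The hypothesis on $R$ can always be arranged by passing to a finite covering, since $\pi_1(M)$ is residually finite. For the principal congruence coverings $M_i$ of a compact arithmetic hyperbolic four-manifold, the injectivity radius is bounded below by a positive multiple of $\log\Vol(M_i)$ when the volume is large \cite{Murillo}. Therefore,

\begin{corollary}
Let $M_i$ be such a sequence of coverings, with volumes tending to infinity. There is $b>0$ such that, for all large $i$ and all $1\leq l\leq\chi(M_i)^b$, neither of the manifolds
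$$M_i\#\,l(S^2\times S^2),\qquad M_i\#\,l({\bf CP}^2\#\overline{\bf CP}{}^2)$$
carries an Einstein metric.
\end{corollary}

The manifold $\#\,l(S^2\times S^2)$ is itself Einstein for every $l$ \cite{BL}. So the first family consists of connected sums of two Einstein manifolds.

\vspace{.3cm}

{\it Remark}: The gap in Theorem \ref{four} cannot grow faster than exponentially. Fine and Premoselli \cite{FP} construct closed hyperbolic four-manifolds $M_i$, with injectivity radii $R_i\to\infty$, which contain null-homologous totally geodesic surfaces $\Sigma_i$ of area at most $Ce^{CR_i}$. They show that, for large $i$, the double covering $N_i$ of $M_i$ branched along $\Sigma_i$ carries an Einstein metric which is not locally symmetric. For these manifolds
$$0<\chi(N_i)-2\chi(M_i)=-\chi(\Sigma_i)\leq Ce^{CR_i}.$$

\end{document}
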